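\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[Optimal average Fourier decay in high dimensions]{Optimal average Fourier decay of measures near half the ambient dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractal measure, Fourier transform, spherical average}

\begin{document}

\begin{abstract}
We prove that the spherical averages of the Fourier transform of an $\alpha$-dimensional measure on $\R^d$ decay at the best possible rate whenever $\alpha\le d/2-C_0/d$, where $C_0$ is an absolute constant. This is false for $d/2<\alpha<d$, and for the paraboloid it is already false for $(d-1)/2<\alpha<d$. If we also take an $L^p$ mean over the radius, with $1<p\le d/C_0$, the threshold is exactly $d/2$.
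\end{abstract}

\maketitle

\section{Introduction}

Consider a finite measure $\mu$ on $\R^d$, its Fourier transform $\widehat\mu(\xi)=\int e^{-ix\cdot\xi}d\mu(x)$, and the spherical averages
$$
\sigma_\mu(r):=\|\widehat\mu(r\,\cdot\,)\|^2_{L^2(\mathbb S^{d-1})}.
$$
Mattila \cite{M} related their decay to the distance set problem. The measures of interest are the following.

\begin{definition}
Let $0<\alpha\le d$. A positive Borel measure $\mu$ on the unit ball is called $\alpha$-dimensional if
$$
c_\alpha(\mu):=\sup_{x\in\R^d,\ r>0}r^{-\alpha}\mu(B(x,r))<\infty .
$$
\end{definition}

Write $\|\mu\|$ for the total mass. Mattila's problem is to find $\beta_d(\alpha)$, the supremum of those $\beta$ such that\footnote{The constants implicit in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $d$ and on the exponents involved, but not on the scale or the measure. The letter $C$ is reserved for \emph{absolute} constants, independent of $d$, which may change from line to line.}
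$$
\sigma_\mu(R)\lesssim c_\alpha(\mu)\|\mu\|R^{-\beta}
$$
for all $R>1$ and all $\alpha$-dimensional $\mu$. Testing on a ball of radius $1/(10R)$ shows that $\beta_d(\alpha)\le\alpha$. The planar problem was solved by Mattila \cite{M} and Wolff \cite{W}. For $d\ge3$, following work of Erdo\u{g}an \cite{E} and of Luc\`a and Rogers \cite{LR}, the best published lower bounds that we know of are
$$
\beta_d(\alpha)\ge\left\{
\begin{array}{lll}
\alpha,&\alpha\in(0,\frac{d-1}2],&\text{(Mattila \cite{M})}\\[6pt]
\frac{d-1}2,&\alpha\in[\frac{d-1}2,\frac d2],&\text{(Mattila \cite{M})}\\[6pt]
\frac{d-1}d\,\alpha,&\alpha\in[\frac d2,d],&\text{(Du et al.\ \cite{DGOWWZ}, Du--Zhang \cite{DZ})}.
\end{array}\right.
$$
In the other direction, Luc\`a and Rogers \cite{LR} proved for $d\ge4$ that
\begin{equation}\label{LRupper}
\beta_d(\alpha)\le\alpha-\frac{2\alpha-d}{d},
\end{equation}
and Du \cite{Du} lowered this further when $d/2<\alpha<d$. Thus the initial range in which $\beta_d(\alpha)=\alpha$ ends somewhere between $(d-1)/2$ and $d/2$. Our main result places the end within $C_0/d$ of the larger value.

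\begin{theorem}\label{main}
There is an absolute constant $C_0$ such that, for all $d\ge2$,
$$
\beta_d(\alpha)\ge\min\Big\{\alpha,\ \frac d2-\frac{C_0}d\Big\}.
$$
In particular, $\beta_d(\alpha)=\alpha$ whenever $0<\alpha\le d/2-C_0/d$.
\end{theorem}

When $d>2C_0$, this improves the bounds above for $\frac{d-1}2<\alpha\le\frac{d+1}2-\frac{2C_0}d$. At $\alpha=d/2$, the gap between the upper and lower bounds falls from $1/2$ to $C_0/d$.

The earlier lower bounds also hold for the paraboloid, where the problem has recently been solved in $\R^3$ by Zhao and Zhao \cite{ZZ}. Theorem~\ref{main} does not. Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV} showed that the parabolic exponent is at most $\frac{(d-1)(\alpha+1)}{d+1}$, and this is less than $\alpha$ as soon as $\alpha>\frac{d-1}2$. So no argument that uses only curvature can prove the theorem.

We can reach $d/2$ itself after averaging in the radius. For $1\le p\le\infty$, let $\beta_{d,p}(\alpha)$ be the supremum of those $\beta$ such that
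$$
\Big(\fint_R^{2R}\sigma_\mu(r)^p\,dr\Big)^{1/p}\lesssim c_\alpha(\mu)\|\mu\|R^{-\beta}.
$$
Then $\beta_d(\alpha)=\beta_{d,\infty}(\alpha)\le\beta_{d,p}(\alpha)\le\alpha$.

\begin{theorem}\label{mean}
Let $1\le p\le d/C_0$. Then $\beta_{d,p}(\alpha)=\alpha$ for all $0<\alpha\le d/2$.
\end{theorem}

For $p=2$ this is the estimate needed in Mattila's approach to the Falconer conjecture; a proof of that conjecture in every dimension was recently announced in \cite{OAI}. The range of $\alpha$ in Theorem~\ref{mean} is sharp for each $p>1$, as the example behind \eqref{LRupper} shows.

\begin{proposition}\label{sharp}
Let $d/2<\alpha<d$. Then $\beta_{d,p}(\alpha)\le\alpha-\big(1-\frac1p\big)\frac{2\alpha-d}d$.
\end{proposition}

One would like to take $p=\infty$ in Theorem~\ref{mean}, which would give $\beta_d(d/2)=d/2$ for large $d$. We have not been able to prove or disprove this. The constant $C_0$ is effective but large, so our theorems say nothing new in low dimensions.

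The key ingredient is a sum-product estimate, Lemma~\ref{count}, whose strength grows linearly with the dimension. Since the sphere is a quadric, $\sigma_\mu(R)$ is controlled by a superposition of bilinear forms with phases $Rs\,x\cdot y/2$. At dimension $d/2$, such a form can only be large if parts of $\mu$ are approximate groups, dual to each other after dilation by $s$. We show that, once the parts are suitably coloured, two of the same colour can be dual for very few $s$.

The use of additive energy in an uncertainty principle at the critical dimension is due to Dyatlov and Zahl \cite{DyZ}. That an approximate group cannot tolerate many dilations is the principle behind Bourgain's projection theorem \cite{Bo}. We quantify it with Gaussian tools from information theory, which lose nothing from one scale to the next, and then add scales in the spirit of Mann's theorem \cite{Ma}. Addition of scales also plays a role in \cite{ZZ}.

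We prove Proposition~\ref{sharp} in the next section. The Gaussian tools are collected in Section~\ref{gauss}, and the measure is decomposed in Section~\ref{decomp}. Section~\ref{counting} contains the proof of the sum-product estimate, and the two theorems are deduced in Section~\ref{proofs}.

\section{Proof of Proposition~\ref{sharp}}

We use the lattice measure of \cite{LR}. Let $q=R^{\alpha/d}$, and let $\mu$ be the uniform probability measure on
$$
\big(q^{-1}\Z^d\cap B(0,1/2)\big)+B\big(0,1/(10R)\big).
$$
A ball of radius $r\le1$ has measure $O(q^{-d}(rR)^d)$ if $r\le1/R$, measure $O(q^{-d})$ if $1/R\le r\le1/q$, and measure $O(r^d)$ otherwise. Hence $c_\alpha(\mu)\lesssim1$.

If $|\xi|\le2R$ and $\xi$ is within $1/10$ of $2\pi q\Z^d$, then $x\cdot\xi$ is within $1/4$ of $2\pi\Z$ on the support of $\mu$, so that $|\widehat\mu(\xi)|\ge1/2$. Such $\xi$ occupy a volume $\simeq R^{d-\alpha}$ of the annulus $R\le|\xi|\le2R$. Their moduli lie within $1/10$ of numbers $2\pi q\sqrt m$ with $m$ an integer, and so they belong to a set $F\subset[R,2R]$ of measure $O((R/q)^2)$. By polar coordinates and H\"older's inequality,
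$$
R^{-\alpha}\lesssim\frac1R\int_F\sigma_\mu(r)\,dr\lesssim R^{(1-\frac{2\alpha}d)(1-\frac1p)}\Big(\fint_R^{2R}\sigma_\mu(r)^p\,dr\Big)^{1/p}.
$$
The proposition follows by letting $R\to\infty$.\hfill$\Box$

\section{Gaussian observations}\label{gauss}

All our random vectors take values in $\R^d$ and have finite second moments. The letter $Z$, with or without indices, denotes a standard Gaussian vector that is independent of the others. Symmetric matrices are ordered as quadratic forms, and $\|\cdot\|_1$ is the trace norm.

Given a random vector $a$, a random variable $w$ and $u\in\R$, set $Y=e^ua+Z$ and define
$$
M_{a|w}(u):=e^{2u}\,\E\Cov(a\,|\,Y,w)=\E\Cov(Z\,|\,Y,w),\qquad \I_{a|w}(u):=I(a;Y\,|\,w),
$$
where $I$ is mutual information. We omit $w$ when it is constant. One should think of $\I_a(u)$ as the entropy of $a$ at scale $e^{-u}$, and of $M_a(u)$ as recording the directions in which $a$ is spread out at that scale.

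By the law of total covariance,
\begin{equation}\label{mono}
0\le M_{a|w}\le M_a\le\Id,\qquad\text{and}\qquad M_a\le M_{a+b}\quad\text{if $a,b$ are independent}.
\end{equation}
For the last inequality, note that $M_a=M_{a+b|b}$. If $f$ is the density of $Y$, then $\nabla\log f(Y)=-\E[Z|Y]$, and so
\begin{equation}\label{fisher}
\Id-M_a(u)=\Cov\big(\E[Z|Y]\big)=\int\frac{\nabla f\,\nabla f^T}{f},
\end{equation}
the Fisher information matrix of $Y$. We will use de Bruijn's identity in the form given by Guo, Shamai and Verd\'u \cite{GSV}:
\begin{equation}\label{immse}
\I_{a|w}(u)=\int_{-\infty}^u\tr M_{a|w}(l)\,dl.
\end{equation}

We also need two elementary bounds. If every cube of side $e^{-u}$ contains $a$ with probability at most $\theta$, then $f\lesssim\theta$, so that
\begin{equation}\label{lower}
\I_a(u)\ge\log(1/\theta)-O(1).
\end{equation}
If $a$ lies in one of $m$ given cubes of side $e^{-u}$, except with probability $\theta$, then
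\begin{equation}\label{upper}
\I_a(u)\le\log(m+1)+O(1)+\tfrac12d\theta\log\big(1+e^{2u}\theta^{-1}\E|a|^2\big).
\end{equation}
This follows by conditioning on which of the $m+1$ possibilities occurs, since Gaussians maximise entropy for a given second moment.

The next two lemmas are proved in the appendix. The first is a localised form of Stam's uncertainty principle \cite{St}.

\begin{lemma}\label{uncertainty}
Let $\psi$ be a compactly supported Lipschitz function with $\|\psi\|_2=1$. Let $a$ and $\zeta$ have densities $|\psi|^2$ and $(2\pi)^{-d}|\widehat\psi|^2$, and let $b=2e^{-N}\zeta$. Then
$$
M_a(u)+M_b(N-u)\ge\Id,\qquad u\in\R.
$$
\end{lemma}

\begin{lemma}\label{shift}
Let $0\le\theta\le1$ and let $J$ be a bounded interval. Then
$$
\int_J\|M_a(u+\theta)-M_a(u)\|_1\,du\le C\int_J\tr(M_a-M_a^2)+d.
$$
\end{lemma}

Finally, we show that if adding copies of $a$ creates little entropy, then $M_a$ is close to a projection at most scales. This is in the spirit of Hochman's inverse theorem \cite{H}, but here the constant does not depend on $d$. The use of Hermite polynomials goes back to Brown \cite{Br}.

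\begin{lemma}\label{projection}
Let $a^{(m)}$ be the sum of $m$ independent copies of $a$. Then
$$
\int_{-\infty}^N\tr(M_a-M_a^2)\le8\big(\I_{a^{(4)}}(N)-\I_a(N)\big).
$$
\end{lemma}

\begin{proof}
Fix $u$ and write $u'=u-\frac12\log2$ and $M_m=M_{a^{(m)}}$. Norms are taken in $L^2$ of the probability space. For independent copies $a_1,a_2$ of $a$, set
$$
Y_k=e^ua_k+Z_k,\qquad\rho_k=\E[Z_k|Y_k],\qquad Z_*=\frac{Z_1+Z_2}{\sqrt2},\qquad\rho=\frac{\rho_1+\rho_2}{\sqrt2}.
$$
We bound the distance $\Delta$ from $\rho$ to the functions of $Z_*$ from both sides.

Let $F=\Id-M_1(u)$ and $r_k=\rho_k-FZ_k$. Since $\E\rho_kZ_k^T=\E\rho_k\rho_k^T=F$, the components of $r_k$ are orthogonal to the affine functions of $Z_k$, and
$$
\|r_k\|^2=\tr(F-F^2)=\tr(M_1-M_1^2)(u).
$$
Thus the Hermite expansion of $\E[r_k|Z_k]$ starts in degree two. Conditioning on $Z_*$ multiplies the terms of degree $n$ by $2^{-n/2}$, so $\|\E[r_k|Z_*]\|\le\frac12\|r_k\|$. Now $\rho-FZ_*=(r_1+r_2)/\sqrt2$ has norm $\|r_1\|$, while its conditional expectation given $Z_*$ has norm at most $\|r_1\|/\sqrt2$. Therefore
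$$
\Delta^2\ge\tfrac12\tr(M_1-M_1^2)(u).
$$

For the upper bound, let $c=e^{u'}(a_1+a_2)$ and $\rho_c=\E[Z_*|c+Z_*]$. This is a conditional expectation of $\rho=\E[Z_*|Y_1,Y_2]$, so by \eqref{fisher},
$$
\|\rho-\rho_c\|^2=\tr\big(M_2(u')-M_1(u)\big).
$$
Let $c'$ be an independent copy of $c$, and define $\rho_{c'}$ and $\rho_{c+c'}$ in the same way, with the same $Z_*$. Then $\rho_{c+c'}$ is a conditional expectation of both $\rho_c$ and $\rho_{c'}$, at squared distance $\tr(M_4-M_2)(u')$ from each. As $\rho_c$ and $\rho_{c'}$ are independent and identically distributed given $Z_*$,
$$
\|\rho_c-\E[\rho_c|Z_*]\|^2=\tfrac12\|\rho_c-\rho_{c'}\|^2\le2\tr(M_4-M_2)(u').
$$
The last two displays give $\Delta^2\le4\tr(M_4(u')-M_1(u))$. We integrate over $u\le N$ and use \eqref{immse}.
\end{proof}

\section{The decomposition into approximate groups}\label{decomp}

Let $R$ be a large integer and partition $[0,1)^d$ into cubes of side $1/R$, which we call cells. We say that a positive measure $\mu$ on $[0,1)^d$ is \emph{admissible at scale $R$} if it has constant density on each cell and
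\begin{equation}\label{frostman}
\mu(Q)\le r^{d/2}\quad\text{for every axis-parallel cube $Q$ of side $r\ge1/R$}.
\end{equation}
In particular $\|\mu\|\le1$, and the density is at most $R^{d/2}$. For $0\le\nu\le\mu$, define
$$
\Phi_\nu(s):=\sup_{|g|,|h|\le1}\Big|\iint g(x)h(y)e^{-iRs\,x\cdot y/2}\,d\nu(x)d\nu(y)\Big|.
$$
This is a continuous even function, bounded by $\|\nu\|^2$. Both theorems will follow from the next estimate.

\begin{proposition}\label{key}
There is an absolute constant $C_*$ with the following property. Let $0<\kappa\le2$, let $R$ be sufficiently large in terms of $d$ and $\kappa$, and set $K=R^\kappa$. If $\mu$ is admissible at scale $R$, then $[0,1)^d$ can be partitioned into $O(1)$ sets so that
$$
R\int_{\{1\le s\le K^{1/d}\,:\ \Phi_\nu(s)\ge1/K\}}\Phi_\nu(s)\,ds\le K^{C_*/d}\|\nu\|^2
$$
whenever $0\le\nu\le\mu$ and $\nu$ is carried by one of the sets.
\end{proposition}

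In this section and the next we write
$$
N=\log R,\qquad E=\log K,
$$
and $A\lessapprox B$ means $A\le K^CB$ with $C$ absolute. We write $A\approx B$ if also $B\lessapprox A$. As $R$ is large, every quantity that is $O(1)$ is at most $E/d$.

We recall two facts about finite subsets of an abelian group; see \cite{TV}. The Balog--Szemer\'edi--Gowers theorem states that if $L\ge2$ and $x_1+x_2=x_3+x_4$ has at least $(\#X)^3/L$ solutions in $X$, then there is $A\subset X$ with $\#A\ge L^{-C}\#X$ and $\#(A+A)\le L^C\#A$. The Pl\"unnecke--Ruzsa inequality states that if $\#(A+A)\le L\,\#A$, then the iterated sumsets satisfy $\#(kA-lA)\le L^{k+l}\#A$.

\begin{lemma}\label{pieces}
There is a partition of $[0,1)^d$ into unions of cells $H_0,H_1,\dots,H_n$, with $n\lessapprox1$, such that
\begin{itemize}
\item[(i)] $\Phi_\nu(s)<1/K$ if $s\ge1$ and $\nu\le\mu$ is carried by $H_0$;
\item[(ii)] for $j\ge1$, the density of $\mu$ is $\approx R^{d/2}$ on $H_j$, and the set $A_j$ of lower corners of the cells of $H_j$ satisfies $\#A_j\approx\#(A_j+A_j)\approx R^{d/2}$.
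\end{itemize}
\end{lemma}

\begin{proof}
We choose $H_1,H_2,\dots$ in turn. Identify each cell with its lower corner $k$. Let $f(k)$ be the measure of the cell if it has not yet been used, and zero otherwise. Then $f\le R^{-d/2}$ and $\sum f\le1$. Consider
$$
\mathcal E=\sum_{k_1+k_2=k_3+k_4}f(k_1)f(k_2)f(k_3)f(k_4).
$$

Suppose that $\mathcal E>K^{-5}R^{-d/2}$, and let $X=\{f\ge K^{-6}R^{-d/2}\}$, so that $\#X\le K^6R^{d/2}$. The terms in which some $k_m\notin X$ contribute at most $4K^{-6}R^{-d/2}$. Hence $X$ contains $\gtrapprox R^{3d/2}$ additive quadruples, and the Balog--Szemer\'edi--Gowers theorem provides a set $A_j\subset X$ as in (ii). Since $\mu(H_j)\gtrapprox1$, this can happen only $\lessapprox1$ times.

Once $\mathcal E\le K^{-5}R^{-d/2}$, let $H_0$ consist of the unused cells. If $\nu\le\mu$ is carried by $H_0$, then $\|\nu*\nu\|_2^2\lesssim R^d\mathcal E$. By H\"older's inequality and Plancherel's theorem,
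$$
\Phi_\nu(s)^4\le\sup_{|g|\le1}R^{d/2}\int|\widehat{g\nu}(Rsy/2)|^4dy\lesssim R^{-d/2}\|\nu*\nu\|_2^2\lesssim K^{-5},
$$
which gives (i).
\end{proof}

To each $j\ge1$ we attach two random vectors. Let $\chi_j$ be the indicator function of $H_j$ and let $\psi_j=\chi_j*\chi_j/\|\chi_j*\chi_j\|_2$. Let $a_j$, $\zeta_j$ and $b_j=2\zeta_j/R$ be associated to $\psi_j$ as in Lemma~\ref{uncertainty}. From now on we abbreviate $M_j=M_{a_j}$.

With $V=R^{-d/2}$, we have $|H_j|\approx|H_j\pm H_j|\approx V$, and so $\|\chi_j*\chi_j\|_2^2\approx V^3$ by Cauchy--Schwarz. It follows that
\begin{equation}\label{densities}
|\psi_j|^2\lessapprox V^{-2}\chi_j*\chi_j\lessapprox\mu*\mu,\qquad|\widehat\psi_j|^2\lessapprox V^{-3}|\widehat\chi_j|^4.
\end{equation}
Each partial derivative of $\chi_j$ has total variation at most $2R|H_j|$, so that $\|\nabla\psi_j\|_2\lessapprox R$ and $\E|b_j|^2\lessapprox1$.

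By \eqref{frostman}, \eqref{densities} and \eqref{lower}, and since $\I_{a_j}(0)=O(1)$,
\begin{equation}\label{frostM}
\int_0^u\tr M_j\ge\frac{du}2-CE,\qquad0\le u\le N.
\end{equation}
By the Pl\"unnecke--Ruzsa inequality and \eqref{upper},
\begin{equation}\label{totalM}
\I_{a_j}(N)\le\I_{a_j^{(4)}}(N)\le\frac{dN}2+CE.
\end{equation}
Lemma~\ref{projection} then gives
\begin{equation}\label{projM}
\int_0^N\tr(M_j-M_j^2)\le CE.
\end{equation}

For $i,j\ge1$, let $S_{ij}$ be the set of $s\in[1,K^{1/d}]$ such that
$$
\sup_{|g|,|h|\le1}\Big|\int_{H_j}\int_{H_i}g(x)h(y)e^{-iRs\,x\cdot y/2}\,d\mu(y)d\mu(x)\Big|\ge\frac1{2Kn^2}.
$$

\begin{lemma}\label{dual}
Let $s\in S_{ij}$, and take $a_i$ and $b_j$ to be independent. Then
$$
\I_{b_j+sa_i}(N)\le\frac{dN}2+CE.
$$
\end{lemma}

\begin{proof}
By \eqref{densities} and Plancherel's theorem, we can choose $C$ so that the set $\Gamma=\{|\widehat\chi_j|\ge K^{-C}V\}$ satisfies
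$$
\PP(\zeta_j\notin\Gamma)\le1/K,\qquad|\Gamma|\lessapprox1/V.
$$
Let $\Gamma_0=-\frac{Rs}2H_i$. As $1\le s^d\le K$, we have $|\Gamma_0|\approx1/V$. We claim that any $\Gamma_1\subset\Gamma$ with $\PP(\zeta_j\in\Gamma_1)\ge1/K$ meets some translate of $-\Gamma_0$ in measure $\gtrapprox1/V$.

For $m=0,1$, there are functions $\gamma_m$, bounded by one and supported in $\Gamma_m$, such that $G_m(x)=\int\gamma_m(\zeta)e^{ix\cdot\zeta}d\zeta$ satisfies
$$
\int_{H_j}|G_m|\gtrapprox1.
$$
For $m=0$, this is the hypothesis $s\in S_{ij}$ after the change of variables $\zeta=-Rsy/2$, because the density of $\mu$ is at most $R^{d/2}$. For $m=1$, we take $\gamma_1=\widehat\chi_j/|H_j|$ on $\Gamma_1$, so that by \eqref{densities},
$$
\int_{H_j}G_1=\frac1{|H_j|}\int_{\Gamma_1}|\widehat\chi_j|^2\gtrapprox\PP(\zeta_j\in\Gamma_1).
$$
Thus $\int_{H_j}|G_m|^2\gtrapprox1/V$, and Plancherel's theorem in $x$ yields
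\begin{align*}
V^{-2}&\lessapprox\int_{H_j-H_j}\int_{\R^d}|G_0(x)G_1(x+y)|^2\,dxdy\\
&\lessapprox V\|\mathbf 1_{\Gamma_0}*\mathbf 1_{\Gamma_1}\|_2^2\lessapprox V^{-1}\|\mathbf 1_{\Gamma_0}*\mathbf 1_{\Gamma_1}\|_\infty.
\end{align*}
This proves the claim.

We apply the claim repeatedly, each time removing a translate of $-\Gamma_0$ from $\Gamma$. After $\lessapprox1$ steps, what remains has probability less than $1/K$. So, except with probability $2/K$, the vector $b_j$ lies in one of $\lessapprox1$ translates of $sH_i$. In that case $b_j+sa_i$ lies in one of $\lessapprox1$ translates of $s(H_i+H_i+H_i)$, and these are covered by $\lessapprox R^{d/2}$ cubes of side $1/R$. The lemma now follows from \eqref{upper}, in which the last term is $O(1)$.
\end{proof}

The set $S_{ij}$ can be large, for example when $H_i$ and $H_j$ are neighbourhoods of orthogonal $d/2$-planes. We exclude this by colouring the pieces. For each $u\in\frac Ed\Z\cap[0,N]$, round the entries of $\int_0^uM_j$ down to multiples of $E/d^2$, and call the resulting list the \emph{colour} of $j$. As $N/E=1/\kappa$, there are $O(1)$ colours. If $i$ and $j$ have the same colour, then
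\begin{equation}\label{colour}
\Big\|\int_0^u(M_i-M_j)\Big\|_1\le2E,\qquad0\le u\le N.
\end{equation}

\begin{lemma}\label{count}
If $i$ and $j$ have the same colour, then $R\,|S_{ij}|\le K^{C/d}$.
\end{lemma}

We postpone the proof to the next section.

\begin{proof}[Proof of Proposition~\ref{key}]
The partition consists of $H_0$ and, for each colour, the union of the $H_j$ of that colour. If $\nu$ is carried by $H_0$, the domain of integration is empty. Otherwise, absorbing $d\nu/d\mu$ into $g$ and $h$, we have
$$
\Phi_\nu(s)\le\frac1{2K}+\sum_{i,j}\nu(H_i)\nu(H_j)\mathbf 1_{S_{ij}}(s),
$$
where only pairs of the same colour contribute. When $\Phi_\nu(s)\ge1/K$, the first term can be absorbed into the left-hand side. We then integrate and apply Lemma~\ref{count}.
\end{proof}

\section{Proof of Lemma~\ref{count}}\label{counting}

Since $S_{ij}\subset[1,K^{1/d}]$, it is enough to prove that
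\begin{equation}\label{goal}
\log\#S\le CE/d
\end{equation}
for every $1/R$-separated set $S\subset S_{ij}$ of diameter at most one. Each difference of two elements of $S$ will make $M_i$ close to a reflection of $\Id-M_j$. Two reflections give an approximate period of $M_i$, and too many periods would force $M_i$ to be nearly constant. The constant would have to be $\frac12\Id$, which is far from a projection.

\subsection*{Step 1: the reflection inequality}
Take $a=a_i$ and $b=b_j$ to be independent. For $s\in S$, define
$$
x_s=b+sa+R^{-1}Z_0,\qquad P_s(l)=M_{a|x_s}(l),\qquad Q_s(l)=\Id-M_{x_s}(N-l),
$$
with the same $Z_0$ for every $s$. By \eqref{mono} and Lemma~\ref{uncertainty}, we have $P_s\le M_i$ and $Q_s\le M_j$. We claim that
\begin{equation}\label{close}
\int_0^N\tr(M_i-P_s)+\int_0^N\tr(M_j-Q_s)\le CE.
\end{equation}

By Lemma~\ref{uncertainty} and \eqref{totalM}, $\I_b(N)\ge\int_0^N\tr(\Id-M_j)\ge dN/2-CE$. Using the chain rule and Lemma~\ref{dual}, the first integral in \eqref{close} is therefore at most
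$$
\I_a(N)-\I_{a|x_s}(N)\le I(a;x_s)=\I_{b+sa}(N)-\I_b(N)\le CE.
$$
For the second, $\I_{x_s}(N)\le\I_{b+sa}(N)+\frac d2\log2$, so that
$$
\int_0^N\tr Q_s\ge dN-\I_{x_s}(N)\ge dN/2-CE.
$$
Comparing with \eqref{totalM}, we obtain \eqref{close}.

Now let $s\ne s'$ belong to $S$, and set $v=N+\log|s-s'|\in[0,N]$. Since $x_{s'}=x_s+(s'-s)a$,
$$
M_{x_{s'}}(u)\ge M_{x_{s'}|x_s}(u)=P_s(u+v-N).
$$
In other words,
\begin{equation}\label{reflect}
P_s(l)+Q_{s'}(v-l)\le\Id,\qquad l\in\R.
\end{equation}

\subsection*{Step 2: the choice of scales}
Let $C_1$ be a large absolute constant, to be fixed in Step 4. If $N<C_1E/d$, then \eqref{goal} is trivial. Otherwise, let $k_0=O(1)$ be the largest integer with $2^{-k_0}N\ge C_1E/d$, and write $D_k=(2^{-k-1}N,2^{-k}N]$.

The numbers $\int_{D_k}\tr(M_i-P_s)$, for $0\le k\le k_0+2$, lie in $[0,CE]$. After replacing $S$ by a subset of comparable cardinality, we can suppose that each of them varies by at most $E/(k_0+3)$ as $s$ ranges over $S$.

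Next, divide the convex hull of $S$ into four equal intervals, keep the points in a most popular one, and repeat until a single point $s'$ remains. This takes at least $\log_4\#S$ steps. At each step, some point of the current set is at a distance from $s'$ of at least half the current diameter, and the diameter then drops by a factor of at least four. This produces a $\log2$-separated set
$$
\V\subset\{N+\log|s-s'|\,:\,s\in S\setminus\{s'\}\},\qquad\#\V\ge\log_4\#S.
$$
For $v\in\V$, let $s(v)$ be a corresponding element of $S$. Write $Q=Q_{s'}$ and
$$
E_k=\max_{s\in S}\int_{D_k}\tr(M_i-P_s)+\int_{D_k}\tr(M_j-Q)+\int_{D_k}\tr(M_i-M_i^2).
$$
By \eqref{close}, \eqref{projM} and the pigeonholing,
\begin{equation}\label{sumE}
\sum_{k=0}^{k_0+2}E_k\le CE.
\end{equation}

\subsection*{Step 3: the reflection inequality is nearly an equality}
For $v\in\V$, the function
$$
g_v(l)=\tr\big(\Id-P_{s(v)}(l)-Q(v-l)\big)
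$$
is nonnegative by \eqref{reflect}. Let $G_k$ be the maximum of $\int_{v/4}^{3v/4}g_v$ over $v\in\V\cap D_k$, with $G_k=0$ if there is no such $v$. We will show that
\begin{equation}\label{sumG}
\sum_{k=0}^{k_0}G_k\le CE.
\end{equation}
It is important to bound the sum, and not only each term, since $k_0$ depends on $d$ and $\kappa$.

Restrict $k$ to a residue class modulo three, and list the maximisers in increasing order as $v_1,\dots,v_m$. Then $v_{h-1}\le v_h/4$. Define $u_0=0$ and $u_h=v_h-u_{h-1}$. Inductively $0\le u_{h-1}\le v_h/4$, so the interval $[u_{h-1},u_h]$ is symmetric about $v_h/2$ and contains $[v_h/4,3v_h/4]$. By the symmetry,
$$
\int_{v_h/4}^{3v_h/4}g_{v_h}\le\int_{u_{h-1}}^{u_h}\tr(\Id-M_i-M_j)+\int_{u_{h-1}}^{u_h}\tr\big(M_i-P_{s(v_h)}+M_j-Q\big).
$$
The first terms on the right sum to $\int_0^{u_m}\tr(\Id-M_i-M_j)$, which is at most $CE$ by \eqref{frostM}. Among the second terms, the one with $h=1$ is at most $CE$ by \eqref{close}. The others sum to at most $2\sum_kE_k$, because $u_h\ge3u_{h-1}$ and so each $D_k$ meets at most two of the intervals. This proves \eqref{sumG}.

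Setting $F_k=G_k+E_k+E_{k+1}+E_{k+2}$, we conclude that $\sum_{k\le k_0}F_k\le CE$ and
\begin{equation}\label{equality}
\int_{v/4}^{3v/4}\big\|M_i(l)+M_j(v-l)-\Id\big\|_1\,dl\le F_k,\qquad v\in\V\cap D_k.
\end{equation}

\subsection*{Step 4: counting the scales in one dyadic interval}
Fix $k\le k_0$ with $\V\cap D_k\neq\emptyset$, and write $r=2^{-k}N$ and $\ell=r/100$. Choose $\W\subset\V\cap D_k$, of diameter at most $\ell$, with $\#\W\ge\frac1{50}\#(\V\cap D_k)$. Take $v_0\in\W$ and set
$$
l_0=\frac{v_0-\ell}2,\qquad J=\Big[l_0,\,l_0+\frac\ell{100}\Big].
$$
On $[0,\ell]$ we consider the pseudometric
$$
\varrho(x,y)=\int_J\|M_i(l+x)-M_i(l+y)\|_1\,dl.
$$

We first bound $\varrho$ from above. Let $v,v'\in\W$. By \eqref{equality}, both $M_i(l)$ and $M_i(l+v-v')$ are within $F_k$ of $\Id-M_j(v'-l)$, in the $L^1$ norm over $|l-v_0/2|\le\ell$. Combining this with Lemma~\ref{shift}, we find that
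$$
\varrho(x,y)\le C(F_k+d)\quad\text{whenever}\quad x-y\in\W-\W+[-1,1].
$$
Call such $x,y\in[0,\ell]$ adjacent. Any two points are joined by a path of adjacent points; let $y_0,\dots,y_m$ be a shortest one. The sets $y_{2h}+\W+[0,\frac12]$ are disjoint, since otherwise the path could be shortened. Each has measure $\frac12\#\W$, and they all lie in an interval of length $r$. Hence $m\le4r/\#\W$, and
\begin{equation}\label{above}
\varrho(x,y)\le\frac{Cr}{\#\W}(F_k+d),\qquad x,y\in[0,\ell].
\end{equation}

Now we bound the average of $\varrho$ from below. Let $A(l)=\fint_l^{l+\ell}M_i$. The interval $[l_0,l_0+\ell]$ is symmetric about $v_0/2$, so \eqref{equality} and \eqref{colour} give $\|A(l_0)-\frac12\Id\|_1\le CE/\ell$. Therefore
$$
\|A(l)-\tfrac12\Id\|_1\le\frac d{100}+\frac{CE}\ell,\qquad l\in J.
$$
A symmetric matrix $B$ with operator norm at most $c$ satisfies $\tr B^2\le c\|B\|_1$. Using this twice, together with \eqref{projM}, we have for $l\in J$ that
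\begin{align*}
\fint_0^\ell\fint_0^\ell\|M_i(l+x)-M_i(l+y)\|_1\,dxdy&\ge2\fint_l^{l+\ell}\tr M_i^2-2\tr A(l)^2\\
&\ge\frac d2-2\tr\big(A(l)-\tfrac12\Id\big)^2-\frac{CE}\ell\\
&\ge\frac d2-\frac d{100}-\frac{CE}\ell.
\end{align*}
None of the constants $C$ depends on $C_1$, and $E/\ell\le100d/C_1$. We can thus fix $C_1$ so that the last line is at least $d/4$. Then the average of $\varrho$ is at least $d\ell/400$, and comparing with \eqref{above} we obtain
$$
\#(\V\cap D_k)\le50\,\#\W\le C(F_k/d+1).
$$

Finally we sum over $k\le k_0$. The remaining elements of $\V$ are $\log2$-separated and lie in $[0,C_1E/d]$. Altogether $\#\V\le CE/d+O(1)$, which proves \eqref{goal}.\hfill$\Box$

\section{Proof of Theorems~\ref{main} and \ref{mean}}\label{proofs}

Let $\gamma=C_*/d$ and $C_0=2C_*$. We will prove that $\beta_{d,p}(\alpha)\ge\alpha$, where $p$ is the exponent conjugate to $q$, in each of the following cases:
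\begin{itemize}
\item[(A)] $q=1$ and $0<\alpha\le d/2-2\gamma$;
\item[(B)] $q=1+\gamma\le2$ and $0<\alpha\le d/2$.
\end{itemize}
Case (A) gives Theorem~\ref{main}, because $\beta_d$ is nonnegative and nondecreasing. In case (B) we have $p\ge d/C_0$, so Theorem~\ref{mean} follows by H\"older's inequality. We fix a small $\varepsilon>0$ with $1/\varepsilon$ an integer.

\begin{lemma}\label{Lq}
Let $R$ be large and let $\mu$ be admissible at scale $R$, with $\|\mu\|\le R^{\alpha-d/2}$. In either case, $[0,1)^d$ can be partitioned into $O(1)$ sets so that
$$
\Big(R\int_1^{R^{\varepsilon/d}}\Phi_\nu(s)^q\,ds\Big)^{1/q}\lesssim R^\varepsilon\|\nu\|
$$
whenever $0\le\nu\le\mu$ and $\nu$ is carried by one of the sets.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{key} with $K_m=R^{m\varepsilon}$ for $1\le m\le2/\varepsilon$, and take the common refinement of the partitions. The set where $K_m^{-1}\le\Phi_\nu\le K_{m-1}^{-1}$ contributes at most
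$$
K_{m-1}^{1-q}K_m^\gamma\|\nu\|^2\le R^\varepsilon K_m^{1+\gamma-q}\|\nu\|^2
$$
to $R\int\Phi_\nu^q$. This is at most $R^\varepsilon\|\nu\|^q$: in case (A) because $K_m^\gamma\|\nu\|\le1$, and in case (B) because $\|\nu\|\le1$. On the remaining set, $\Phi_\nu\le\min\{R^{-2},\|\nu\|^2\}\le\|\nu\|/R$, and so its contribution is also at most $R^\varepsilon\|\nu\|^q$.
\end{proof}

Now let $\mu$ be $\alpha$-dimensional with $c_\alpha(\mu)=1$. We can suppose that $R$ is large, but it need not be an integer. Let $\mu_R$ be the convolution of $\mu$ with the uniform probability measure on $B(0,1/(10R))$. Then $\sigma_\mu(r)\lesssim\sigma_{\mu_R}(r)$ for $r\le2R$. Let $\overline\mu$ be the measure whose density on each cube of the grid $R^{-1}\Z^d$ is the supremum of the density of $\mu_R$ there. Then $\mu_R\le\overline\mu$, and
\begin{equation}\label{bar}
\overline\mu(Q)\lesssim r^\alpha\quad\text{for every cube $Q$ of side $r\ge1/R$}.
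\end{equation}

\subsection*{The partition}
Let $\eta=\varepsilon^2/(2d)$, and consider the $O(1)$ integers $j\ge-1$ for which $t_j=R^{-j\eta}$ is at least $R^{\varepsilon-1}$. Set
$$
\lambda_j=\lceil16Rt_j\rceil\in[R^\varepsilon,R^2],\qquad\ell_j=\lambda_j/R.
$$
Given a cube $Q$ of the grid $\ell_j\Z^d$ and a measure $\nu$, let $\nu^Q$ be the image of $cR^\alpha\lambda_j^{-d/2}\nu|_Q$ under the homothety that takes $Q$ to $[0,1)^d$. By \eqref{bar}, if $c>0$ is small enough in terms of $d$, then $\overline\mu^Q$ gives measure at most $(r\lambda_j)^\alpha\lambda_j^{-d/2}$ to cubes of side $r\ge1/\lambda_j$. So $\overline\mu^Q$ satisfies the hypotheses of Lemma~\ref{Lq} at scale $\lambda_j$.

For each $j$, label a point of $Q$ by the parities of the grid coordinates of $Q$, and by the index of the set containing it in the partition of $Q$ given by Lemma~\ref{Lq}. Taking the labels for all $j$ together, we partition $\R^d$ into $O(1)$ sets. By the triangle inequality, it suffices to prove that
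\begin{equation}\label{final}
\Big(\fint_R^{2R}\sigma_\nu(r)^p\,dr\Big)^{1/p}\lesssim R^{-\alpha+3\varepsilon}\|\nu\|,
\end{equation}
where $\nu$ is the restriction of $\mu_R$ to one of these sets.

\subsection*{Passing to quadratic phases}
Let $\chi\ge0$ be smooth, supported in $B(0,4)$ and equal to one on $B(0,3)$, and define
$$
\Theta_\nu(t)=\int|\widehat\nu(\xi)|^2\chi(\xi/R)\,e^{-it|\xi|^2/R}\,d\xi.
$$
As $\nu$ is supported in $B(0,2)$, we have $|\widehat\nu|^2\lesssim|\widehat\nu|^2*(1+|\cdot|)^{-A}$ for any fixed large $A$. For $R\le r\le2R$, this gives
\begin{align*}
\sigma_\nu(r)&\lesssim R^{1-d}\int\frac{|\widehat\nu(\xi)|^2\chi(\xi/R)}{1+R^{-2}(|\xi|^2-r^2)^2}\,d\xi+R^{-d}\|\nu\|\\
&=\frac{R^{1-d}}2\int_\R e^{-|t|}e^{itr^2/R}\,\Theta_\nu(t)\,dt+R^{-d}\|\nu\|.
\end{align*}
By the Hausdorff--Young inequality in the variable $r^2/R$, the estimate \eqref{final} will follow from
\begin{equation}\label{theta}
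\Big(R\int_\R e^{-q|t|}|\Theta_\nu(t)|^q\,dt\Big)^{1/q}\lesssim R^{d-\alpha+3\varepsilon}\|\nu\|.
\end{equation}
The density of $\nu$ is $O(R^{d-\alpha})$, so $|\Theta_\nu|\lesssim R^{d-\alpha}\|\nu\|$ by Plancherel's theorem. This deals with $|t|\le R^{\varepsilon-1}$ and with $|t|\ge R^\eta$. It remains to treat each of the ranges $T_j=\{R^{-\eta}t_j\le|t|\le t_j\}$.

\subsection*{A single range of times}
Fix $j$ and write $\lambda=\lambda_j$ and $\ell=\ell_j$. We have $\Theta_\nu(t)=\iint k_t(x-y)\,d\nu(x)d\nu(y)$, where
$$
k_t(z)=\int\chi(\xi/R)\,e^{i(z\cdot\xi-t|\xi|^2/R)}d\xi.
$$
Integration by parts gives $|k_t(z)|\lesssim R^d(R|z|)^{-A}$ when $|z|\ge16|t|$. Because of the parity labels, distinct cubes $Q$ that are charged by $\nu$ are at distance at least $\ell$. For $t\in T_j$, we have $\ell\ge16|t|$ and $R\ell\ge R^\varepsilon$, so that
\begin{equation}\label{local}
|\Theta_\nu(t)|\le\sum_Q|\Theta_{\nu|_Q}(t)|+O(R^{-2}\|\nu\|).
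\end{equation}

The kernel $k_t$ is the convolution of $(R/|t|)^{d/2}e^{iR|z|^2/(4t)}$ with a function whose $L^1$ norm is $O(1)$. After rescaling $Q$ to the unit cube, the only term of $R|x-y-h|^2/(4t)$ that involves both $x$ and $y$ becomes $\mp\lambda s\,x\cdot y/2$, where
$$
s=\ell/|t|\in[1,17R^\eta]\subset[1,\lambda^{\varepsilon/d}].
$$
Undoing the normalisation of $\nu^Q$, and using $R/|t|=R^2s/\lambda$, we obtain
$$
|\Theta_{\nu|_Q}(t)|\lesssim\Big(\frac R{|t|}\Big)^{d/2}R^{-2\alpha}\lambda^d\,\Phi_{\nu^Q}(s)\lesssim R^{d-2\alpha+\varepsilon}\lambda^{d/2}\,\Phi_{\nu^Q}(s),
$$
with $\Phi$ defined at scale $\lambda$. As $R\,|dt|\le\lambda\,|ds|$, Lemma~\ref{Lq} yields
$$
\Big(R\int_{T_j}|\Theta_{\nu|_Q}(t)|^q\,dt\Big)^{1/q}\lesssim R^{d-2\alpha+\varepsilon}\lambda^{d/2+\varepsilon}\|\nu^Q\|\lesssim R^{d-\alpha+3\varepsilon}\nu(Q).
$$
Summing over $Q$ with \eqref{local} and Minkowski's inequality, and then over $j$, we arrive at \eqref{theta}. Since $\varepsilon$ is arbitrary, both theorems follow.\hfill$\Box$

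\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{uncertainty}]
Let $\varphi$ be the square root of the standard Gaussian density, and set $\psi_y(x)=\psi(x)\varphi(y-e^ux)$. Then $|\psi_y(x)|^2$ is the joint density of $a$ and $Y=e^ua+Z$. Consider
$$
f(\xi)=(2\pi)^{-d}\int|\widehat{\psi_y}(\xi)|^2dy.
$$
Since $\int\varphi(y)\varphi(y+k)\,dy=e^{-|k|^2/8}$, a comparison of characteristic functions shows that $f$ is the density of $\zeta+\frac12e^uZ$.

Fix a unit vector $\omega$ and let $m(y)=\E[a\cdot\omega\,|\,Y=y]$. As $m$ is real,
$$
\partial_\omega f=2(2\pi)^{-d}\,\mathrm{Re}\int\overline{\widehat{\psi_y}}\,\big(\partial_\omega+im(y)\big)\widehat{\psi_y}\,dy.
$$
By Cauchy--Schwarz in $y$ and Plancherel's theorem in $\xi$,
$$
\int\frac{(\partial_\omega f)^2}f\le4\iint\big(x\cdot\omega-m(y)\big)^2|\psi_y(x)|^2\,dxdy=4e^{-2u}\,\omega^TM_a(u)\,\omega.
$$
Now $e^{N-u}b+Z=2e^{-u}(\zeta+\frac12e^uZ)$, so its Fisher information matrix is $\frac14e^{2u}$ times that of $f$. By \eqref{fisher}, we conclude that $\Id-M_b(N-u)\le M_a(u)$.
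\end{proof}

\begin{proof}[Proof of Lemma~\ref{shift}]
Write $M=M_a(u)$, $c=e^ua$ and $\tau=e^{2\theta}-1$. Observing $e^\theta c+Z$ is equivalent to observing both $Y=c+Z_1$ and $Y'=\sqrt\tau\,c+Z_2$, because $(Y+\sqrt\tau\,Y')/\sqrt{1+\tau}$ is a sufficient statistic. The error $c'=c-\E[c|Y]$ has covariance $M$, and from $Y$ and $Y'$ we know $\sqrt\tau\,c'+Z_2$. The best linear estimate of $c'$ from this leaves an error with covariance $M(\Id+\tau M)^{-1}$. Hence
$$
M_a(u+\theta)\le(1+\tau)M(\Id+\tau M)^{-1}\le B:=M+\tau(M-M^2).
$$
Since also $M\le B$,
\begin{align*}
\|M_a(u+\theta)-M\|_1&\le\tr\big(B-M_a(u+\theta)\big)+\tr(B-M)\\
&=2\tau\tr(M-M^2)+\tr M_a(u)-\tr M_a(u+\theta).
\end{align*}
The integral of the last two terms over $J$ is at most $\theta d$, and the lemma follows.
\end{proof}

\end{document}
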